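\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\unit}{\mathbf{e}}
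\newcommand{\ev}{\mathrm{ev}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\cl}{\mathrm{cl}}

\title[Obstructed correspondences and Teleman's conjecture]{Obstructed Lagrangian correspondences and Teleman's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth symplectic quotient of a Hamiltonian $G$-manifold $Y$. Lau, Leung and Li identified the equivariant Floer cohomology of an invariant Lagrangian with the Floer cohomology of its quotient, provided that the moment-level correspondence is weakly unobstructed. We remove this hypothesis. For every equivariant bulk deformation of $Y$, exactly one bulk deformation of $X$ makes the correspondence unobstructed, and every bulk deformation of $X$ arises in this way. The two deformed Fukaya categories are isomorphic as curved filtered $A_\infty$ categories.

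For torus actions this gives the local, open-string form of Teleman's conjecture with no positivity assumption. An example shows that the statement fails if the quotient may be deformed only by classes of degree at most two.
\end{abstract}

\maketitle

\section{Introduction}

Let a compact connected Lie group $G$ act on a symplectic manifold $Y$ with proper moment map $\mu$, and suppose that the action on $Z=\mu^{-1}(0)$ is free. The quotient $X=Z/G$ is a closed symplectic manifold. Teleman predicted how its mirror sits inside the mirror of $Y$.

\begin{conjecture}[Teleman \cite{Tel}]\label{conj}
Suppose that $G$ is a torus. A Landau--Ginzburg mirror $(\check Y,W)$ of $Y$ carries a holomorphic map $F$ to the complexified dual torus, and the restriction of $W$ to a suitable fibre of $F$ is a Landau--Ginzburg mirror of $X$.
\end{conjecture}

Lau, Leung and Li \cite{LLL} studied a local form of this conjecture, in which a mirror is the weak Maurer--Cartan space of a Lagrangian together with its disc potential. An invariant Lagrangian $L\subset Z$ is related to $\bar L=L/G$ by the correspondence
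\[
L^\pi=\{(y,[y]):y\in Z\}\subset Y^-\times X .
\]
Given a weak bounding cochain on the Borel space $L^\pi_G$, their main theorem \cite[Theorem 1.5]{LLL} identifies the weak Maurer--Cartan spaces and the Floer cohomology rings of $L_G$ and $\bar L$. However, such a cochain need not exist, even when $Y$ and $X$ are toric and Fano.

\begin{example}\label{ex:intro}
Let the circle act diagonally on $Y=(\bP^1)^3$, and reduce near the minimum of $\mu$, so that $X=\bP^2$. The potential of a suitable torus in $Y$ is $\sum_i(T^az_i+T^{a'}z_i^{-1})$ with $a'>2a$. On the fibre $z_1z_2z_3=1$, its critical points of valuation zero have the critical values
\[
3T^a\zeta+3T^{a'}\zeta^{-1},\qquad \zeta^3=1 .
\]
For every K\"ahler parameter, the critical values of the mirror of $\bP^2$ form an equilateral triangle. These three numbers do not. The example comes from \cite{LLL}, where the discrepancy is traced to discs of Maslov index $-2$ bounded by $L^\pi$.
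\end{example}

We show that the obstruction of $L^\pi_G$ determines a canonical bulk deformation of $X$, and that the comparison always holds after this deformation. We also allow bulk deformations of $Y$. Their parameter space is
\[
\cB_Y=\bigl(H^{\even}(BG)\oplus H_G^{\even,>0}(Y)\bigr)\,\widehat\otimes\,\Lambda_+ .
\]
For $\fb=(\fb_0,\fb_+)\in\cB_Y$, the class $\fb_+$ is inserted at interior marked points. The class $\fb_0$ is added to the curvature, and for a torus it selects the fibre of $F$. Let $\kappa_\cl(\fb)\in H^{\even}(X;\Lambda_+)$ be the image of $\fb_0+\fb_+$ under the Kirwan map.

Let $\bL$ be a finite list of cleanly intersecting invariant Lagrangian branes in $Z$, and let $\bar\bL$ be the list of their quotients. We write $\cF_G(Y,\bL;\fb)$ and $\cF(X,\bar\bL;\fc)$ for the canonical models of the bulk-deformed curved Fukaya categories. We write $CF_G(L^\pi;\fb,\fc)$ for that of the equivariant Floer algebra of $L^\pi$. These are defined in Section \ref{sec:equiv}.

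\begin{theorem}\label{main}
Under Setup \ref{setup}, there is a map
\[
\kappa:\cB_Y\longrightarrow H^{\even}(X;\Lambda_+),
\]
independent of $\bL$ and of the perturbation data, with the following properties.
\begin{enumerate}
\item \textup{(Theorem \ref{thm:kappa})} The algebra $CF_G(L^\pi;\fb,\fc)$ has a bounding cochain if and only if $\fc=\kappa(\fb)$. The map $\kappa$ is surjective, and its linear part modulo $\Lambda_+$ is $\kappa_\cl$.
\item \textup{(Theorem \ref{thm:equiv})} For every $\fb$ and every $\bL$, there is an isomorphism of unital, curved, filtered $A_\infty$ categories
\[
\cF(X,\bar\bL;\kappa(\fb))\;\cong\;\cF_G(Y,\bL;\fb).
\]
\item \textup{(Corollary \ref{cor:mc})} This isomorphism identifies the weak Maurer--Cartan spaces, the disc potentials, and the Floer cohomologies of all pairs of objects with equal potentials.
\end{enumerate}
\end{theorem}

There is no assumption on unobstructedness, Maslov indices or equivariant transversality. The hypothesis of \cite{LLL} on $L^\pi_G$ turns out to hold exactly when $\kappa(0)$ is a multiple of $1\in H^0(X)$ (Remark \ref{rem:LLL}).

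For a torus, Corollary \ref{cor:teleman} gives the local form of Conjecture \ref{conj} for every fibre of $F$ over $(1+\Lambda_+)^{\dim G}$, with $X$ deformed by $\kappa$. This deformation cannot be omitted, nor absorbed into the choice of a fibre and a K\"ahler parameter.

\begin{theorem}[Theorem \ref{thm:sharp}]
In Example \ref{ex:intro}, the conclusion of Theorem \ref{main}(2) fails for every $\fb=(\fb_0,0)$ with $\fb_0$ of degree two, if $\kappa(\fb)$ is replaced by any class in $H^0(X;\Lambda_+)\oplus H^2(X;\Lambda_+)$.
\end{theorem}

The proof of Theorem \ref{main} rests on the homotopy equivalence $L^\pi_G\simeq X$. Because of it, the Maurer--Cartan equation of $L^\pi_G$ can be solved uniquely for the bulk class of $X$. The solution is independent of the boundary deformation, and hence of all choices. Fukaya's tri-module then yields an $A_\infty$ functor. We do this up to a finite order on a single finite-dimensional approximation of the Borel space, and pass to the limit algebraically.

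As in \cite{LLL}, the analytic input is the Kuranishi theory of Fukaya, Oh, Ohta and Ono and its extension to quilts in \cite{Fuk}. We quote its gluing and perturbation theorems, and apply them with interior marked points in Proposition \ref{prop:ops}.

\subsection*{Relation to other works}
The Borel model is due to Kim, Lau and Zheng \cite{KLZ}, and its use for correspondences is due to \cite{LLL}. Tri-modules and cyclic elements come from Fukaya \cite{Fuk}. The method of cancelling obstructions by bulk classes comes from \cite[Theorem 3.8.41]{FOOO}.

Daemi and Fukaya \cite{DF} announced that the equivariant Fukaya category of $Y$ is equivalent to some bulk deformation of the Fukaya category of $X$, by an argument with $L^\pi$ and equivariant Kuranishi structures. Their statement is the counterpart of Theorem \ref{main}(2) for $\fb=0$. Its proof was deferred, and we know of no published one. Xiao \cite{Xiao} cancelled the obstruction of $L^\pi$ by a form pulled back from $X$, assuming that suitable equivariant Kuranishi structures and perturbations exist. We use the same idea in the Borel model, where that assumption is not needed. A treatment of the obstruction by equivariant bulk deformation is also announced in \cite{LLL}. Beyond these statements, Theorem \ref{main} covers all bulk parameters on both sides and proves that the matching between them is canonical.

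Under semipositivity assumptions, Woodward and Xu \cite{WX} constructed an $A_\infty$ morphism to the Fukaya algebra of $\bar L$ from vortices. Kim \cite{Kim} compared disc potentials of tori in GIT quotients under positivity assumptions. For the closed-string side see \cite{Woo,PT}, and for singular circle quotients see \cite{CHLL}. The map $\kappa$ plays the role of Woodward's quantum Kirwan map \cite{Woo}. We do not prove that the two agree, and we do not treat quantum cohomology or non-free actions.

\medskip
Section \ref{sec:alg} contains the homological algebra. Section \ref{sec:equiv} sets up the bulk-deformed equivariant theory. Theorem \ref{main} and its application to Teleman's conjecture are proved in Section \ref{sec:corr}, and the toric example is treated in Section \ref{sec:toric}.

\section{Truncated $A_\infty$ structures and cyclic elements}\label{sec:alg}

Subsection \ref{ss:wt} fixes a notion of truncation and recalls canonical models. In Subsection \ref{ss:cyc} we obtain a functor from a cyclic element, and in Subsection \ref{ss:lim} we remove the truncation.

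\subsection{Weights and canonical models}\label{ss:wt}
Let $\Lambda_0$ be the Novikov ring over $\C$, with maximal ideal $\Lambda_+$. Fix a discrete submonoid $\bG\subset\R_{\ge0}$ and a number $\epsilon>0$ such that all nonzero elements of $\bG$ are at least $2\epsilon$.

Our $A_\infty$ categories have a fixed finite set of objects. They are $\Z/2$-graded, $\bG$-gapped, curved and strictly unital, with units $\unit$. Functors are unital and are the identity on objects, and they may have a constant term. Curvatures and constant terms have coefficients in $\Lambda_+$. Tensor products run over composable strings. Signs follow the Koszul rule for shifted degrees, as in \cite{FOOO}.

Write $m_k=\sum_{\gamma\in\bG}T^\gamma m_{k,\gamma}$, and give $m_{k,\gamma}$ the \emph{weight} $\gamma+k\epsilon$. Use the same weight for functors and modules, not counting the module input. A structure of \emph{level} $E$ consists of the components of weight at most $E$, subject to the relations of weight at most $E$. This makes sense because no factor in a term of a relation has larger weight than the term itself. It is the partial $A_\infty$ structure of \cite[Chapter 21]{FOOOK}.

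Let $\Lambda_E$ be the ring of $\bG$-gapped elements of $\Lambda_0$ modulo the powers $T^\gamma$ with $\gamma>E$. Let $\fm_E$ be its maximal ideal. If $b$ is odd with coefficients in $\fm_E$, a structure of level $E$ determines
\[
m(e^b)=\sum_k m_k(b,\dots,b)
\]
over $\Lambda_E$. We call $b$ a \emph{weak bounding cochain} with potential $W$ if $m(e^b)=W\unit$, and a \emph{bounding cochain} if moreover $W=0$. A functor $f$ sends $b$ to $f_*b=\sum_kf_k(b,\dots,b)$, preserving these notions and the potential.

We use homological perturbation in the following form \cite[Section 5.4]{FOOO}, \cite[Section 2.3]{LLL}. Let $A$ be a category of level $E$. Choose a contraction of $(A,m_{1,0})$ onto its cohomology which satisfies the usual side conditions and fixes the units. It gives a category $HA$ of level $E$ with $m_{1,0}=0$, called the canonical model, and a functor $\iota:HA\to A$. Likewise, a unital $(A,B)$-bimodule $D$ gives a unital $(HA,HB)$-bimodule $HD$, whose energy-zero actions are the induced actions on cohomology. The operations of $HA$ are sums over trees. Each vertex increases the weight by at least $\epsilon$, so these trees have at most $E/\epsilon$ vertices.

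\subsection{Cyclic property}\label{ss:cyc}
Fukaya \cite[Proposition 6.6]{Fuk} uses a cyclic element to transport a bounding cochain. The next lemma is the universal form of his argument. A dot denotes the energy-zero action on cohomology.

\begin{lemma}\label{lem:cyc}
Let $D$ be a unital left $A$, right $B$ bimodule of level $E$. For each object $j$, let $\one_j\in D(j,j)$ be even and closed for the energy-zero differential. Suppose that $\theta(y)=\one\cdot y$ is a bijection from the energy-zero cohomology of $B$ to that of $D$. Then there is a functor $f:HA\to HB$ of level $E$ with $\one\cdot f_{1,0}(x)=x\cdot\one$.
\end{lemma}

\begin{proof}
Replace $A$, $B$ and $D$ by their canonical models. Let $\Delta$ be the coproduct of the bar construction, and let $\hat m$ be its codifferential. The bimodule operation $n$ satisfies
\begin{equation}\label{eq:bimod}
n(\hat m\otimes1\otimes1+1\otimes1\otimes\hat m)+n(1\otimes n\otimes1)(\Delta\otimes1\otimes\Delta)=0 .
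\end{equation}
Let $u$ be the map which inserts $\one$. It is odd for the shifted grading. For a sequence $f=(f_k)$, with associated coalgebra map $\hat f$, put
\[
P(f)=n(1\otimes u\otimes\hat f)\Delta .
\]
The $(0,0)$ component of $P(f)$ vanishes. Its $(k,\gamma)$ component is $\theta\circ f_{k,\gamma}$ plus terms involving only components of $f$ of smaller weight. Hence $P(f)=0$ has a unique solution, by induction on the weight. Its $(1,0)$ component is the formula in the statement.

Put $\delta=m\hat f-f\hat m$. Then
\[
\hat m\hat f-\hat f\hat m=\hat\delta:=(\hat f\otimes\delta\otimes\hat f)(\Delta\otimes 1)\Delta .
\]
Compose \eqref{eq:bimod} with $(1\otimes u\otimes\hat f)\Delta$. The last term becomes $n(1\otimes P(f)\otimes\hat f)(\Delta\otimes1)\Delta=0$. As $u$ is odd, the other two give
\[
n(\hat m\otimes u\otimes\hat f)\Delta=n(1\otimes u\otimes\hat m\hat f)\Delta .
\]
The identity $P(f)\hat m=0$ gives
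\[
n(\hat m\otimes u\otimes\hat f)\Delta=n(1\otimes u\otimes\hat f\hat m)\Delta .
\]
Therefore $n(1\otimes u\otimes\hat\delta)\Delta=0$. A component of $\delta$ of least weight is thus killed by $\theta$. So $\delta=0$, and $f$ satisfies the functor equations.

It remains to check unitality. We have $f_{1,0}(\unit)=\unit$ because $\unit\cdot\one=\one\cdot\unit$. For $(k,\gamma)\ne(1,0)$, evaluate the $(k,\gamma)$ component of $P(f)$ on a string containing $\unit$. In each term other than $\theta\circ f_{k,\gamma}$, the unit enters either $n$ or a component of $f$ of smaller weight. By induction that component vanishes unless it is $f_{1,0}$, and then a unit again enters $n$. Since $D$ is unital, such a term is zero unless $(k,\gamma)=(1,0)$. Hence $f_{k,\gamma}$ vanishes on the string.
\end{proof}

\begin{corollary}\label{cor:strict}
A strict functor $r:A\to B$ of level $E+\epsilon$ induces a functor $HA\to HB$ of level $E$, whose $(1,0)$ component is the map induced by $r$ on cohomology.
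\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:cyc} to $D=B$, with $A$ acting through $r$ and $\one=\unit$.
\end{proof}

\subsection{Limits}\label{ss:lim}
Fix finite-dimensional morphism spaces with units. Let $\Gamma_E$ be the set of unital sequences $(f_{k,\gamma})$ of level $E$ with $f_{1,0}=\mathrm{id}$. It is a finite-dimensional affine space. Composition is polynomial, and so is inversion, which is computed by induction on the weight. Thus $\Gamma_E$ is an algebraic group. It acts algebraically on the structures of level $E$ by transport. Write $m\sim_Em'$ if the truncations of $m$ and $m'$ lie in one orbit.

\begin{lemma}\label{lem:lim}
Let $N$ run over all large integers.
\begin{enumerate}
\item Let $m^N$ be structures of level $N$ with $m^{N+1}\sim_Nm^N$. Then there is an untruncated structure $m$ with $m\sim_Nm^N$ for all $N$.
\item Untruncated structures with $m\sim_Nm'$ for all $N$ are isomorphic by a functor with $f_{1,0}=\mathrm{id}$.
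\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Gamma_{N+1}\to\Gamma_N$ is onto, by extension by zero. We can therefore transport each $m^{N+1}$ in turn so that it extends $m^N$. This proves (1).

For (2), let $I_N\subset\Gamma_N$ be the set of elements carrying $m$ to $m'$. It is a coset of the stabiliser $S_N$ of $m$. For fixed $N$, the images of the groups $S_{N'}$ in $\Gamma_N$ form a decreasing sequence of closed subgroups, which must stabilise. The images of the sets $I_{N'}$ are nested cosets of these subgroups, so they also stabilise. The stable images form a tower of nonempty sets and surjections. Any element of its inverse limit is the required isomorphism.
\end{proof}

\section{Equivariant de Rham model with bulk deformations}\label{sec:equiv}

We recall the Borel spaces in Subsection \ref{ss:borel} and construct the deformed operations in Subsection \ref{ss:ops}. In Subsection \ref{ss:low} we extract the equivariant category from the finite-dimensional approximations.

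\subsection{Borel spaces}\label{ss:borel}

\begin{setup}\label{setup}
The group $G$ is compact and connected. The Hamiltonian $G$-manifold $Y$ is connected, its moment map $\mu$ is proper, and $G$ acts freely on $Z=\mu^{-1}(0)\neq\emptyset$. We fix an invariant compatible almost complex structure on $Y$, tame at infinity if $Y$ is not closed, and give $X$ the reduced one. We also fix an oriented equivariant real vector bundle $V$ on $Y$.

The list $\bL=(L_i)$ consists of finitely many closed, connected, oriented, invariant Lagrangians in $Z$ with pairwise clean intersections. Each has an equivariant $V$-relative spin structure and a flat complex line bundle pulled back from $\bar L_i=L_i/G$.
\end{setup}

Let $EG_l\to BG_l$, $l\ge2$, be the usual increasing sequence of principal $G$-bundles of closed manifolds, with $EG_l$ $(l-1)$-connected. For a $G$-space $S$ put $S_l=EG_l\times_GS$. If $G$ acts freely on $S$, the projection $p:S_l\to S/G$ has fibre $EG_l$. Consequently every local system $\Theta$ on $S_l$ descends to $S/G$, and
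\begin{equation}\label{eq:stable}
p^*:H^d(S/G;\Theta)\xrightarrow{\ \cong\ }H^d(S_l;\Theta)\qquad(d<l).
\end{equation}
We apply this to $S=Z$ and to $S=R_{ij}:=L_i\cap L_j$. Put $\bar R_{ij}=R_{ij}/G$.

A connection identifies the symplectic Borel space $\widehat Y_l=(Y\times T^*EG_l)\sslash G$ with the pull-back of $Y_l\to BG_l$ to $T^*BG_l$. It contains the Lagrangians $L_{i,l}$, and $L^\pi_l\cong Z_l$ is a Lagrangian in $\widehat Y_l^-\times X$ \cite[Sections 3.2--3.4]{LLL}.

Give $\widehat Y_l$ the almost complex structure of $Y$ along the fibres and the Sasaki structure in the horizontal directions. After rescaling the metric of $BG_l$, this structure is tame over any given compact part of $Y$. The projection to $T^*BG_l$ is holomorphic and the zero section is exact. Hence every curve considered below lies in a fibre over a point of $BG_l$. In particular, its energy lies in a discrete monoid that does not depend on $l$. We take $\bG$ to contain this monoid and the exponents of the bulk parameters.

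As background bundles we use $V_l\oplus TBG_l$ on $\widehat Y_l$ and $\bar V=(V\oplus\fg)|_Z/G$ on $X$. Then $L_{i,l}$ and $\bar L_i$ are relatively spin. For $L^\pi_l$, the conventions of \cite{Fuk} require a spin structure on
\[
(V_l\oplus TBG_l)\oplus T\widehat Y_l\oplus\bar V\oplus TL^\pi_l\;\cong\;(V\oplus TX\oplus\fg^{\oplus2}\oplus TBG_l^{\oplus2})^{\oplus2}.
\]
We use the canonical spin structure on the double of an oriented bundle. These choices are compatible with the inclusions $BG_l\subset BG_{l+1}$.

\subsection{The deformed correspondence tri-module}\label{ss:ops}
There are four kinds of moduli spaces: polygons in $\widehat Y_l$, polygons in $X$, discs with boundary on $L^\pi_l$, and quilted strips with seam on $L^\pi_l$. We quote the following results about them.

\begin{itemize}
\item[(K1)] They have oriented Kuranishi structures whose boundaries and corners are fibre products of spaces of the same kinds. These structures are compatible with forgetting boundary inputs that are not corners, and the output evaluation is weakly submersive \cite[Theorems 3.14 and 5.25, Section 12]{Fuk}. The charts are obtained by gluing from a choice of obstruction spaces, and this construction allows interior marked points \cite[Theorem 2.16]{FOOOII}, \cite[Section 12]{Fuk}.
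\item[(K2)] A finite system of such spaces, closed under taking boundary factors and forgetting inputs, has compatible CF-perturbations for which the output evaluation is strongly submersive. Two systems of choices for discs or polygons are joined by a system over $[0,1]$. See \cite[Chapters 21--22]{FOOOK}, \cite[Theorem 2.20]{FOOOII} and \cite[Sections 3, 5, 14]{Fuk}.
\item[(K3)] Integration along the fibres with respect to a CF-perturbation satisfies Stokes' formula, the composition formula and base change \cite[Chapters 9--10]{FOOOK}.
\end{itemize}

Let $\fb\in\cB_Y$ and $\fc\in H^{\even}(X;\Lambda_+)$. Write $\fc=\fc_0+\fc_+$, where $\fc_0$ has degree zero. Represent $\fb_0$, $\fb_+$ and $\fc$ by closed forms on $BG_l$, $Y_l$ and $X$. Below, $\Theta$, $\bar\Theta$ and $\Theta'$ are the orientation local systems of \cite{Fuk}, twisted by the flat line bundles.

\begin{prop}\label{prop:ops}
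For every $E$ and $l$, the following structures of level $E$ exist:
\begin{itemize}
\item a category $A_l(\fb)$ with morphism spaces $\Omega(R_{ij,l};\Theta)$;
\item a category $\bar A(\fc)$ with morphism spaces $\Omega(\bar R_{ij};\bar\Theta)$;
\item an algebra $C_l(\fb,\fc)$ on $\Omega(Z_l)$;
\item a unital left $\bar A$, right $(A_l,C_l)$ tri-module $D_l$ on the spaces $\Omega(R_{ij,l};\Theta')$.
\end{itemize}
Their energy-zero differentials are the de Rham differentials, up to sign. They have the following properties.
\begin{enumerate}
\item[(a)] The operations are polynomial in the bulk forms. The linear part of the curvature of $C_l$, modulo the contributions of nonconstant curves, is $(\fc-\fb_0-\fb_+)|_{Z_l}$. The relations for $C_l$ also hold with $\fc+\eta\alpha$ in place of $\fc$, where $\alpha$ is a closed odd form with coefficients in $\Lambda_+$ and $\eta$ is an odd parameter with $\eta^2=0$.
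\item[(b)] Each operation of $A_l$ or $C_l$ changes the total form degree by at most a constant $c$. This constant depends on $E$, $\epsilon$ and the degrees of the bulk forms, but not on $l$ or the perturbations.
\item[(c)] Any choice of data for $A_{l+1}$ restricts to a choice for $A_l$, and restriction of forms is a strict functor. Any two choices for $A_l$ extend to a category on the spaces $\Omega(R_{ij,l}\times[0,1];\Theta)$, whose restrictions to the ends are strict functors. The same holds for $C_l$, and the second statement holds for $\bar A$.
\item[(d)] For suitable orientations and relative spin structures on the $\bar L_i$, independent of $l$, there are even flat sections $\one_i$ of $\Theta'$ over $L_{i,l}$ with
\[
\one\cdot y=\pm y,\qquad x\cdot\one=\pm p^*x .
\]
Here $x$ and $y$ are classes in $\bar A$ and $A_l$, and the orientation local systems are identified by isomorphisms.
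\end{enumerate}
\end{prop}

We give $\bar\bL$ the brane structures in (d). Without bulk forms, and for one Lagrangian, these are the operations of \cite[Sections 3.7 and 4.1]{LLL}. The bulk insertions are those of \cite[Section 3.8]{FOOO}; see also \cite{AFOOO} for categories.

\begin{proof}
\emph{Step 1: Kuranishi structures.}
The intersection of $L_{j,l}\times\bar L_i$ with $L^\pi_l$ is $R_{ij,l}$. It is clean because $L_i$ and $L_j$ intersect cleanly. So the quilted strips are among those covered by (K1).

Regard a disc on $L^\pi_l$ or a quilted strip as a pair of maps, one to $\widehat Y_l$ and one to $X$. For each of the four kinds of curves, add $\ell$ ordered interior points to the domain of the map to $\widehat Y_l$, and $\ell'$ to the domain of the map to $X$. We use the compactification of \cite[Section 12]{Fuk}, in which the two domains acquire sphere bubbles independently. The added points are the marked points of the second kind there.

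Use the obstruction spaces of the curve with the added points forgotten. The points then only add parameters of the domain. A component that is stable only because of them is constant, of genus zero, and unobstructed. Thus the gluing construction in (K1) gives the charts, and they remain products along the boundary.

We choose the obstruction spaces to be tangent to the fibres of $\widehat Y_l\to T^*BG_l$. This is possible because the linearised operator of a curve covers that of its constant projection, and the latter is surjective with kernel $TBG_l$. A solution of the thickened equation then has holomorphic, hence constant, projection. So every chart consists of maps into fibres, and all its evaluation maps to Borel spaces cover the same map to $BG_l$.

\emph{Step 2: boundaries and perturbations.}
Collisions of interior points in one domain produce sphere bubbles, which have codimension two. Points in different domains do not interact. A point that reaches a boundary, the seam or an end of the strip lies on a new disc or strip component, which may be constant.

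The boundary therefore consists of the same fibre products as without interior points, with one copy for each distribution of the points between the two factors. A factor of energy zero is now allowed whenever an interior point makes it stable. The corners are the corresponding iterated products. Orient each interior point by the complex structure for which its map to $\widehat Y_l$ or $X$ is holomorphic. These factors have even dimension, so the boundary signs are unchanged.

The spaces with energy $\gamma$, $k$ boundary inputs and
\[
\gamma+2\epsilon(\ell+\ell')+\epsilon k\le E
\]
form a finite system. It is closed under taking boundary factors and forgetting inputs. Choose perturbations by (K2). They do not depend on the bulk forms.

\emph{Step 3: operations.}
Besides the de Rham differential, each operation is the sum
\begin{equation}\label{eq:ops}
\sum_{\gamma,\ell,\ell'}\pm\frac{T^\gamma}{\ell!\,\ell'!}\,(\ev_{\mathrm{out}})_!\Bigl(\bigwedge_{j\le\ell}(\ev^Y_j)^*\fb_+\wedge\bigwedge_{j\le\ell'}(\ev^X_j)^*\fc_+\wedge\bigwedge_i\ev_i^*x_i\Bigr),
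\end{equation}
weighted by the holonomies and with the signs of the undeformed operation. The bulk forms are closed and even. Stokes' formula and the composition formula therefore give the $A_\infty$ relations: the factor $1/\ell!$ times the number of distributions $\ell=\ell_1+\ell_2$ is $1/(\ell_1!\,\ell_2!)$, and likewise for $\ell'$. This argument also applies to the even element $\fc_++\eta\alpha$. Compatibility with forgetting boundary inputs gives unitality.

By Step 1 and the projection formula, the operations are multilinear over the closed even forms on $BG_l$. Now add $\fb_0\unit$, $\fc_0\unit$ and $(\fc_0-\fb_0)\unit$ to the curvatures of $A_l$, $\bar A$ and $C_l$ respectively. By multilinearity and unitality, the algebra relations are preserved. The tri-module relation changes by multiplication by $\fc_0-\fb_0-(\fc_0-\fb_0)=0$.

\emph{Step 4: properties \textup{(a)--(c)}.}
We normalise the sign of a bulk insertion so that constant discs contribute $+\fc_+$ to the curvature of $\bar A$. The constant discs on $L^\pi_l$ with one interior point and no input form a copy of $Z_l$. They contribute $\fc_+$ for a point mapped to $X$. They contribute $-\fb_+$ for a point mapped to $\widehat Y_l$, since that domain has the opposite orientation. This proves (a).

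The degree change in \eqref{eq:ops} is the sum of the degrees of the bulk forms minus the relative dimension of $\ev_{\mathrm{out}}$. That dimension is the same as for the moduli space in one fibre $Y$. By compactness it takes finitely many values, which proves (b).

The evaluation $\ev_{\mathrm{out}}$ is strongly submersive, so the charts and perturbations over $BG_{l+1}$ restrict transversally to $BG_l$. Base change gives the first statement of (c). For the second, use (K2), and join cohomologous bulk forms by closed forms over $[0,1]$. Then repeat Step 3 over the base $BG_l\times[0,1]$.

\emph{Step 5: property \textup{(d)}.}
Changing the relative spin structure of $\bar L_i$ by a class in $H^1(\bar L_i;\Z/2)$ twists $\Theta'|_{L_{i,l}}$ by that class. Reversing the orientation of $\bar L_i$ changes the parity of this summand. Since $H^1(L_{i,l};\Z/2)=H^1(\bar L_i;\Z/2)$, we can make the summand trivial and even, as in \cite[Section 6]{Fuk}. Let $\one_i$ be a trivialising section. The choice is independent of $l$, because $TBG_l$ enters only through the canonical spin structure on a double.

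The two actions in (d) come from constant quilted strips with one boundary input. These form a copy of $R_{ij,l}$. The output evaluation is the identity, and the input evaluation is the identity or $p$. Along such a strip,
\[
T\widehat Y_l=TX\oplus(\C\otimes K),\qquad K=\fg\oplus TBG_l .
\]
In the first summand the seam is the diagonal. Unfolding gives the constant strip with boundary conditions $T\bar L_i$ and $T\bar L_j$. In the second summand we have the constant strip with boundary condition $K$ on both sides. Both operators are surjective, with only constant kernels. So these moduli spaces are regular and are left unperturbed. Their orientations identify the local systems, and (d) follows.
\end{proof}

\subsection{The equivariant category}\label{ss:low}
From now on we construct the data at level $E+\epsilon$ and truncate canonical models to level $E$. All contractions are homogeneous for the form degree.

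Let $d_0=\dim X<l$. By \eqref{eq:stable}, $HA_l$ is the direct sum of a \emph{low} part in form degrees at most $d_0$ and a \emph{high} part in form degrees at least $l$. The low part is
\[
H^*(\bar R_{ij};\Theta)=H^*_G(R_{ij};\Theta).
\]
The algebra $HC_l$ splits in the same way, with low part $H^*(X)$.

\begin{lemma}\label{lem:low}
Fix $E$ and let $l$ be large. Then the low part $A_l^\low$ is a subcategory of $HA_l$, and the projection $HA_l\to A_l^\low$ is a strict functor. Up to $\sim_E$, the category $A_l^\low$ is independent of $l$ and of all choices of data. The same holds for $C_l^\low$.
\end{lemma}

\begin{proof}
Put $N=E/\epsilon$. An operation of $HA_l$ has at most $N$ inputs, and its trees have at most $N$ vertices. By Proposition \ref{prop:ops}(b), it changes the total form degree by at most $c'=N(c+1)$. Take $l>(N+1)d_0+c'$. If all inputs are low, the output has degree less than $l$, so it is low. If some input is high, the output has degree greater than $d_0$, so it is high. This proves the first assertion.

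Apply Corollary \ref{cor:strict} to the functors of Proposition \ref{prop:ops}(c). The restrictions to the ends of $[0,1]$ give isomorphisms between the canonical models for different choices. The inclusion $BG_l\subset BG_{l+1}$ gives a functor $HA_{l+1}\to HA_l$. In each case, precompose with the inclusion of the low part and postcompose with the projection. The resulting functor has $(1,0)$ component the identity, so it lies in $\Gamma_E$. The proof for $C_l$ is the same.
\end{proof}

\begin{defn}\label{def:cat}
The category $\cF_G(Y,\bL;\fb)$ is the limit, in the sense of Lemma \ref{lem:lim}, of the categories $A_l^\low$ as $E\to\infty$, with $l$ large for each $E$. The algebra $CF_G(L^\pi;\fb,\fc)$ is the limit of the $C_l^\low$. The category $\cF(X,\bar\bL;\fc)$ is the limit of the $H\bar A$.
\end{defn}

These are well defined up to isomorphism by Lemmas \ref{lem:lim} and \ref{lem:low}. Enlarging $\bG$ or decreasing $\epsilon$ only replaces the truncations by a cofinal family, and we do so freely. The last category is the canonical model of the usual bulk-deformed Fukaya category, since the two agree at every level.

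\begin{remark}
In \cite{LLL}, $CF_G(L)$ is the canonical model of $\varprojlim_l\Omega(L_l)$. Applying Corollary \ref{cor:strict} to the projections from this limit gives an isomorphism from $CF_G(L)$ to $A_l^\low$ at each level. By Lemma \ref{lem:lim}, Definition \ref{def:cat} therefore recovers $CF_G(L)$ when $\fb=0$.
\end{remark}

\section{The obstructed equivariant correspondence}\label{sec:corr}

We construct $\kappa$ in Subsection \ref{ss:kappa} and compare the two Fukaya categories in Subsection \ref{ss:quot}. Subsection \ref{ss:tel} specialises to torus actions.

\subsection{Solving the obstruction}\label{ss:kappa}
Fix $E$, a large $l$, and the data defining $C_l^\low$. Represent cohomology classes by closed forms which depend linearly on them. For $b\in H^{\odd}(X;\fm_E)$, let $\Phi(\fb,\fc,b)$ be the curvature $m(e^b)$ in $C_l^\low(\fb,\fc)$. By Proposition \ref{prop:ops}(a) and the tree formulas, $\Phi$ is a polynomial of the form
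\begin{equation}\label{eq:Phi}
\Phi(\fb,\fc,b)=\fc-\kappa_\cl(\fb)+\Psi(\fb,\fc,b),
\end{equation}
where each monomial of $\Psi$ has degree at least two or has its coefficient in $\fm_E$. All arguments have coefficients in $\fm_E$. Hence $\Psi$ is \emph{contracting}: changing the arguments by elements of valuation at least $v$ changes $\Psi$ by an element of valuation at least $v+2\epsilon$.

\begin{lemma}\label{lem:unique}
For each $\fb$ there is exactly one $\fc\in H^{\even}(X;\fm_E)$ for which $C_l^\low(\fb,\fc)$ has a bounding cochain. For this $\fc$, every element of $H^{\odd}(X;\fm_E)$ is a bounding cochain.
\end{lemma}

\begin{proof}
Fix $\fb$. For each $b$, the iteration $\fc\mapsto\kappa_\cl(\fb)-\Psi(\fb,\fc,b)$ stabilises after a bounded number of steps. It gives the unique solution $\fc(b)$ of $\Phi=0$, and $\fc(b)$ is polynomial in $b$. We must show that it is constant.

Suppose that $\Phi(\fb,\fc,b)=0$, and put $m_1^b(x)=\sum m(b,\dots,b,x,b,\dots,b)$. We claim that $m_1^b$ vanishes on $H^{\odd}(X;\fm_E)$. For $\alpha$ in this space, define $Q(\alpha)$ by
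\[
\Phi(\fb,\fc+\eta\alpha,b)=\eta\,Q(\alpha).
\]
By \eqref{eq:Phi}, $Q$ is the identity plus a linear map which increases the valuation. So $Q$ is a bijection of $H^{\odd}(X;\fm_E)$. The $A_\infty$ relations for the bulk parameter $\fc+\eta\alpha$ imply $m_1^b(m(e^b))=0$. The coefficient of $\eta$ in this identity is $\pm m_1^b(Q(\alpha))=0$. The claim follows.

Now let $b$ be arbitrary, and differentiate $\Phi(\fb,\fc(sb),sb)=0$ with respect to $s\in\C$. We get
\[
\partial_\fc\Phi\Bigl(\frac{d}{ds}\fc(sb)\Bigr)+m_1^{sb}(b)=0 .
\]
The second term vanishes by the claim. The map $\partial_\fc\Phi$ is injective by \eqref{eq:Phi}. Thus $\fc(b)=\fc(0)$.
\end{proof}

\begin{theorem}\label{thm:kappa}
There is a unique map $\kappa:\cB_Y\to H^{\even}(X;\Lambda_+)$ such that $CF_G(L^\pi;\fb,\fc)$ has a bounding cochain exactly when $\fc=\kappa(\fb)$. It has the following properties.
\begin{enumerate}
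\item For $\fc=\kappa(\fb)$, every element of $H^{\odd}(X;\Lambda_+)$ is a bounding cochain.
\item If $\fb-\fb'$ has valuation $v$, then $\kappa(\fb)-\kappa(\fb')-\kappa_\cl(\fb-\fb')$ has valuation greater than $v$.
\item The map $\kappa$ is surjective.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa_E(\fb)$ be the class given by Lemma \ref{lem:unique}. The existence of a bounding cochain is invariant under isomorphism. So by Lemma \ref{lem:low}, $\kappa_E(\fb)$ is independent of $l$ and of the data. By uniqueness, it is compatible with decreasing $E$ and with enlarging $\bG$. Let $\kappa(\fb)$ be the limit of the classes $\kappa_E(\fb)$.

At each level, $CF_G(L^\pi;\fb,\fc)$ is isomorphic to $C_l^\low(\fb,\fc)$. An isomorphism acts bijectively on the odd elements with coefficients in $\fm_E$. Lemma \ref{lem:unique} therefore gives the characterisation of $\kappa$, and also (1).

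For (2), subtract the equations $\kappa_E(\fb)=\kappa_\cl(\fb)-\Psi(\fb,\kappa_E(\fb),0)$ for $\fb$ and $\fb'$. Since $\Psi$ is contracting, $\kappa_E(\fb)-\kappa_E(\fb')$ has valuation at least $v$. The difference of the two $\Psi$ terms then has valuation at least $v+2\epsilon$.

For (3), we use the surjectivity of $H_G^*(Y)\to H^*(X)$, due to Kirwan \cite{Kir}. Her Morse theory for $|\mu|^2$ applies since $\mu$ is proper. Choose a graded subspace $U\subset H^0(BG)\oplus H_G^{\even,>0}(Y)$ which $\kappa_\cl$ maps isomorphically onto $H^{\even}(X)$. Given $\fc$, the equation $\kappa_E(\fb)=\fc$ for $\fb\in U\otimes\fm_E$ reads
\[
\fb=(\kappa_\cl|_U)^{-1}\bigl(\fc+\Psi(\fb,\fc,0)\bigr).
\]
It has a unique solution, because $\Psi$ is contracting. The solutions for different $E$ are thus compatible, and their limit is a preimage of $\fc$.
\end{proof}

\subsection{Application to Fukaya categories of symplectic quotients}\label{ss:quot}

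\begin{theorem}\label{thm:equiv}
For every $\fb\in\cB_Y$ there is an isomorphism
\[
f:\cF(X,\bar\bL;\kappa(\fb))\xrightarrow{\ \cong\ }\cF_G(Y,\bL;\fb)
\]
of unital, curved, filtered $A_\infty$ categories, which sends $\bar L_i$ to $L_i$. Up to signs, $f_{1,0}$ is the pull-back $H^*(\bar R_{ij};\bar\Theta)\to H_G^*(R_{ij};\Theta)$.
\end{theorem}

\begin{proof}
Put $\fc=\kappa(\fb)$. Fix $E$ and a large $l$, and take the four structures of Proposition \ref{prop:ops}. By Lemma \ref{lem:unique}, zero is a bounding cochain of $C_l^\low$. Its image $b_\pi$ under $C_l^\low\to HC_l\to C_l$ is a bounding cochain of $C_l$ over $\Lambda_E$.

Insert $b_\pi$ into all the $C_l$ inputs of $D_l$, and sum over the number of insertions. Each insertion has energy at least $2\epsilon$, so this defines operations of level $E$. In the tri-module relation, the terms containing an operation of $C_l$ combine into terms containing $m(e^{b_\pi})=0$. We thus obtain a unital left $\bar A(\fc)$, right $A_l(\fb)$ bimodule.

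The energy-zero part of this bimodule is that of $D_l$. By Proposition \ref{prop:ops}(d), the elements $\one_i$ satisfy the hypothesis of Lemma \ref{lem:cyc}. Together with Lemma \ref{lem:low}, this gives functors of level $E$
\[
H\bar A(\fc)\longrightarrow HA_l(\fb)\longrightarrow A_l^\low(\fb).
\]
The $(1,0)$ component $\phi$ of the composite is $p^*$ up to signs. It is bijective by \eqref{eq:stable}.

So the two categories in the statement are isomorphic at every level. The orientation local systems have structure group $\{\pm1\}$, so there are only finitely many possibilities for $\phi$. One of them occurs for arbitrarily large $E$. Identify the morphism spaces by this $\phi$, and apply Lemma \ref{lem:lim}(2).
\end{proof}

Write $MC_{weak}$ for the set of weak bounding cochains modulo gauge equivalence.

\begin{corollary}\label{cor:mc}
For each $L\in\bL$, the map $f_*$ is a bijection
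\[
MC_{weak}(\bar L;\kappa(\fb))\xrightarrow{\ \cong\ }MC_{weak}(L_G;\fb),
\]
and $W_{L_G}\circ f_*=W_{\bar L}$. For weak bounding cochains $\bar b_i$ and $\bar b_j$ with equal potentials, there are isomorphisms over $\Lambda_0$
\[
HF\bigl((\bar L_i,\bar b_i),(\bar L_j,\bar b_j);\kappa(\fb)\bigr)\cong HF_G\bigl((L_i,f_*\bar b_i),(L_j,f_*\bar b_j);\fb\bigr),
\]
compatible with units and products.
\end{corollary}

\begin{proof}
Unital $A_\infty$ functors preserve weak bounding cochains, potentials and gauge equivalence \cite[Sections 3.6 and 4.3]{FOOO}. Apply this to $f$ and $f^{-1}$. Inserting the $\bar b_i$ into $f$ gives an isomorphism of the deformed categories, and we take its cohomology.
\end{proof}

Since $\kappa$ is surjective, these results describe $\cF(X,\bar\bL;\fc)$ for every $\fc$. In particular, the undeformed category of $X$ is an equivariant bulk deformation of the category of $Y$.

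\begin{remark}\label{rem:LLL}
The degree-zero part of $\fc$ is simply added to the curvature. So a weak bounding cochain of $L^\pi_G$ with potential $w$ is a bounding cochain for $(\fb,\fc)=(0,-w)$. By Theorem \ref{thm:kappa}, one exists exactly when $\kappa(0)=-w\cdot1$. In that case Corollary \ref{cor:mc} says that $W_{L_G}+w$ is the undeformed potential of $\bar L$. This recovers parts (2) and (3) of \cite[Theorem 1.5]{LLL}.
\end{remark}

\subsection{Application to Teleman's conjecture}\label{ss:tel}
Let $G$ be a torus of rank $r$, and let $\lambda_1,\dots,\lambda_r$ be a basis of $H^2(BG;\Z)$. Following \cite{KLZ,LLL}, the local mirror of $L$ consists of the equivariant cochains $b$ with
\[
m(e^b)=\Bigl(W+\sum_it_i\lambda_i\Bigr)\unit,
\]
and Teleman's map is $F(b)=(e^{t_1},\dots,e^{t_r})$. This equation says that $b$ is a weak bounding cochain with potential $W$ for the bulk parameter $(-t\cdot\lambda,0)$. For $t\in\Lambda_+^r$ we therefore define the fibre of $F$ over $e^t$ to be
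\[
\check Y_t(L)=MC_{weak}\bigl(L_G;(-t\cdot\lambda,0)\bigr).
\]
When the minimal Maslov index of $L$ is nonnegative, $\check Y_0(L)$ is the fibre considered in \cite[Section 4.4]{LLL}.

\begin{corollary}\label{cor:teleman}
For every $t\in\Lambda_+^r$, put $\fc_t=\kappa(-t\cdot\lambda,0)$. Then for every $L\in\bL$,
\[
\bigl(\check Y_t(L),W\bigr)\cong\bigl(MC_{weak}(\bar L;\fc_t),W_{\bar L}\bigr).
\]
Points of $\check Y_t(L_i)$ and $\check Y_t(L_j)$ with equal potentials are isomorphic objects over the Novikov field if and only if the corresponding objects of $X$ are.
\end{corollary}

\begin{proof}
Both statements follow from Corollary \ref{cor:mc}.
\end{proof}

The class $\fc_t$ does not depend on $L$. Thus a single deformation of $X$ serves for all local mirrors, and the Floer-theoretic identifications between different charts agree on the two sides.

\section{The obstruction in a toric example}\label{sec:toric}

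We return to Example \ref{ex:intro}. In \cite[Section 5]{LLL} a bulk deformation of degree four is proposed for it. We prove that no deformation of lower degree suffices.

Let $a'>2a>0$, and give each factor of $Y=(\bP^1)^3$ the area $a+a'$. Let $L$ be the product of three circles of latitude, each bounding a lower disc of area $a$ and an upper disc of area $a'$. Give $L$ its standard spin structure. Let $G=S^1$ act diagonally, and normalise $\mu$ so that $L\subset Z$.

Since $3a<a+a'$, the level $Z$ lies between the minimum of $\mu$ and the next critical value. Hence $Z=S^5$, $X=\bP^2$, and $\bar L$ is the Clifford torus. For $\zeta^3=1$, let $L_\zeta$ be $L$ with the flat line bundle of holonomy $\zeta$ around the boundary of each lower disc. This bundle descends to $\bar L$.

\begin{theorem}\label{thm:sharp}
Let $t\in\Lambda_+$ and $\fc\in H^0(X;\Lambda_+)\oplus H^2(X;\Lambda_+)$. For at least one cube root of unity $\zeta$, the algebras $\cF_G(Y,L_\zeta;(-t\lambda,0))$ and $\cF(X,\bar L_\zeta;\fc)$ are not isomorphic. Consequently $\kappa(-t\lambda,0)$ has a nonzero component in $H^4(X;\Lambda_+)$ for every $t$, and $L^\pi_G$ is not weakly unobstructed.
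\end{theorem}

\begin{proof}
Work at a level $E\ge a+a'$, with $a,a'\in\bG$. Both algebras are defined on $H^*(\bar L)$, whose odd part is $H^1(\bar L)$. We compare their potentials as polynomial maps from the finite-dimensional complex vector space $H^1(\bar L;\fm_E)$ to $\Lambda_E$.

\emph{The equivariant side.}
On $L_l$ there are connection forms $\alpha_1,\alpha_2,\alpha_3$ which restrict on each fibre to the invariant forms dual to the three circles. With a suitable sign for $\lambda$, they satisfy $m_{1,0}(\alpha_i)=\lambda$. Every nonconstant stable disc on $L$ has Maslov index at least two. For inputs of degree one, only index two contributes, and the output is a function which can be computed in each fibre. The classification of discs in \cite{CO} and the boundary divisor formula \cite{Fcyc} give, as in \cite{KLZ},
\begin{gather*}
m\bigl(e^{\sum x_i\alpha_i}\bigr)=(x_1+x_2+x_3-t)\lambda+W_\zeta(x)\unit,\\
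W_\zeta(x)=\sum_i\bigl(T^a\zeta e^{x_i}+T^{a'}\zeta^{-1}e^{-x_i}\bigr).
\end{gather*}

Choose a contraction which represents $H^1(L_l)$ by the forms $\sum y_i\alpha_i$ with $\sum y_i=0$, and which takes $(\alpha_1+\alpha_2+\alpha_3)/3$ as the primitive of $\lambda$. The recursion defining $\iota_*y$ is then solved by $\sum(y_i+t/3)\alpha_i$. So every $y\in H^1(\bar L;\fm_E)$ is a weak bounding cochain of the canonical model, with potential $W_\zeta(y_1+t/3,\,y_2+t/3,\,y_3+t/3)$.

The point $y=0$ is critical by symmetry. At any critical point, $(\partial_i-\partial_j)W_\zeta$ is annihilated by $T^a$ in $\Lambda_E$. This derivative equals $T^a(y_i-y_j)$ times a unit, so $y$ has valuation greater than $E-2a$. It follows that, modulo powers $T^\gamma$ with $\gamma>a'$, every critical value equals
\[
w_\zeta=3T^a\zeta e^{t/3}+3T^{a'}\zeta^{-1}e^{-t/3}.
\]

\emph{The quotient side.}
Use the same data for all three values of $\zeta$. The group $H_2(X,\bar L)$ is generated by three discs of Maslov index two, each with holonomy $\zeta$. So a class of Maslov index $2j$ has holonomy $\zeta^j$. With boundary inputs of degree one and interior inputs of degree two, a tree of total Maslov index $2j$ has output of degree $2-2j$. The $H^0$ component of $m(e^y)$ is therefore
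\[
\fc_0+\zeta P(y),
\]
where $P$ does not depend on $\zeta$.

\emph{Comparison.}
Suppose that the algebras are isomorphic for all three $\zeta$. Each isomorphism induces a polynomial automorphism of $H^1(\bar L;\fm_E)$ which matches the potentials. Hence $P$ has a critical point $y$, and
\[
\fc_0+\zeta P(y)\equiv w_\zeta\qquad(\zeta^3=1)
\]
modulo powers $T^\gamma$ with $\gamma>a'$. Multiply by $\zeta$ and sum over the three roots. The left side gives $0$, and the right side gives $9T^{a'}e^{-t/3}$. This is a contradiction.

The last sentence of the theorem follows from Theorem \ref{thm:equiv} and Remark \ref{rem:LLL}.
\end{proof}

\end{document}
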